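\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\He}{Hess}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\title{The Gaussian phase of the random-phase sine-Gordon model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the two-dimensional random-phase sine-Gordon (Cardy--Ostlund) model has a Gaussian phase at high temperature. The result holds for every strength of the disorder, and includes the integer-valued free field on a random substrate. The disorder-averaged height variance is logarithmic. The thermal fluctuations converge to the Gaussian free field with unrenormalised stiffness, and the thermal mean converges to a multiple of an independent free field. The proof is an induction on convexity bounds for a sequence of renormalised Hamiltonians. It gives two-sided bounds on the covariance, uniformly in the phases, on every graph of quadratic volume growth.
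\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

Two-dimensional height models with a periodic potential are well understood at high temperature, as long as the potential is the same at every site. Fr\"ohlich and Spencer \cite{FS} showed that they are rough, correlation inequalities give a matching upper bound \cite{FP}, and the renormalisation group identifies the scaling limit \cite{DH,Falco,BPR}.

Much less has been proved when the potential at each site is shifted by an independent random phase. This is the model of Cardy and Ostlund \cite{CO}. It describes a crystal surface on a disordered substrate \cite{TD}, and a planar array of pinned flux lines \cite{HF}. The variance of a height difference at distance $r$ is predicted to grow like $(\log r)^2$ at low temperature and like $\log r$ at high temperature. Garban and Sep\'ulveda \cite[Appendix~B]{GS} state the high temperature prediction for all activities $z\in[0,\infty]$, and prove the logarithmic lower bound. To our knowledge, the upper bound has remained open for every $z>0$. It is the upper bound that distinguishes the two phases.

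The existing tools do not apply directly. The correlation inequalities use the symmetry $\varphi\mapsto-\varphi$. The renormalisation group analyses use translation invariance to reduce the marginal direction to a single number, which is then tuned. Random phases destroy both symmetries. In particular the thermal mean of the field does not vanish, and it is this mean that is expected to become super-rough. Related upper bounds, for surfaces in a random external field, are obtained in \cite{DHP}.

\medskip

In this paper we prove the upper bound and identify the scaling limit.

The main idea comes from the work of Bauerschmidt and Bodineau \cite{BB} on the Glauber dynamics of hierarchical models. They integrate out the field one scale at a time. Although the model is not log-concave, each fluctuation measure is, so that the Brascamp--Lieb inequality and the Helffer--Sj\"ostrand representation carry estimates from one scale to the next with summable losses. We apply this scheme to a static, disordered and non-hierarchical problem. It is well suited to disorder because convexity bounds hold uniformly in the field, and changing the phases amounts to shifting the field.

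Two things have to be added. The first concerns the marginal gradient term, which is absent in the hierarchical model and here depends on both position and field. We never compute it. We only keep it between two Gaussian Hessians, a property which a renormalisation step preserves exactly. The second is a short argument showing that the remaining, charged, part of the Hamiltonian contracts. The splitting into neutral and charged parts is standard \cite{DH,Falco,BPR}, and the preservation of convexity under integration goes back to \cite{BL}; see \cite{CDM} for its use in gradient models. The Gaussian decomposition is that of \cite{BD}.

The results are stated in Section~\ref{sec:results}. Section~\ref{sec:induction} carries out one renormalisation step under three assumptions. Section~\ref{sec:arbitrary} verifies these at the first scale, for arbitrary phases. Section~\ref{sec:random} treats random phases.

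\subsection{Periodic potentials with phases}

Let $\Lambda$ be a finite connected graph with graph distance $d$, and assume that it has \emph{quadratic growth}:
\begin{equation}\label{e:growth}
 |\{y: d(x,y)\le r\}|\le Dr^2\qquad(x\in\Lambda,\ r\ge1).
\end{equation}
With $D=5$, this holds for the torus $\Lambda_L=(\Z/L\Z)^2$ and for every finite connected subgraph of $\Z^2$ (free boundary conditions). Let $A=-\Delta$ be the graph Laplacian, so that $(f,Af)=\sum_{x\sim y}(f_x-f_y)^2$ and $\|A\|\le 2D$. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\one$ for the constant function. Inequalities between symmetric matrices are meant as quadratic forms.

Let $\rho_x$, $x\in\Lambda$, be nonzero, locally finite, $2\pi$-periodic measures on $\R$. For $\beta>0$, $m^2\in(0,1]$ and phases $\theta\in\R^\Lambda$, the \emph{thermal expectation} is
\begin{equation}\label{e:model}
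 \avg{F}_\theta\ \propto\ \int F(\varphi-\theta)\,e^{-\frac\beta2(\varphi-\theta,(A+m^2)(\varphi-\theta))}\prod_{x}\rho_x(d\varphi_x).
\end{equation}
The choice $\rho_x(dt)=e^{z\cos t}dt$ gives the sine-Gordon model with energy
\[
 \frac\beta2(\varphi,(A+m^2)\varphi)-z\sum_x\cos(\varphi_x+\theta_x).
\]
The choice $\rho_x=\sum_{n}\delta_{2\pi n}$ corresponds to $z=\infty$. It gives the free field conditioned on $\varphi_x+\theta_x\in2\pi\Z$ for all $x$.

Let $G=\beta^{-1}(A+m^2)^{-1}$ be the covariance of the free field. The mass only serves to normalise the measure. All estimates are uniform in $m$, so for gradient observables they also hold in the limit $m\downarrow0$.

\subsection{Results}\label{sec:results}

In the following theorems, $\beta_0>0$ depends only on $D$, and
\[
 \delta=Ce^{-c/\beta}
\]
with constants $C,c>0$ that depend only on $D$.

\subsubsection{Random phases}

Let the $\theta_x$ be independent and uniform on $[0,2\pi)$, and let $\E$ denote their expectation.

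\begin{theorem}\label{thm:var}
Let $\beta\le\beta_0$. For all $f\in\R^\Lambda$,
\begin{equation}\label{e:laplace}
 e^{\frac12(f,Gf)}\le\E\avg{e^{(f,\varphi)}}_\theta\le e^{\frac{1+\delta}2(f,Gf)} .
\end{equation}
In particular, $(f,Gf)\le\E\avg{(f,\varphi)^2}_\theta\le(1+\delta)(f,Gf)$.
\end{theorem}

Thus on a torus or a square of side $L$, with $m\le1/L$, the variance $\E\avg{(\varphi_x-\varphi_y)^2}_\theta$ is of order $\beta^{-1}\log(1+d(x,y))$, uniformly in $z\in[0,\infty]$.

For the scaling limit, let $f$ be a smooth function of mean zero on $\mathbb T^2=(\R/\Z)^2$. Set $f_L(x)=L^{-2}(f(x/L)-c_L)$ for $x\in\Lambda_L$, where $c_L$ is such that $\sum_xf_L(x)=0$. Let
\[
 v(f)=\beta^{-1}\int_{\mathbb T^2}f\,(-\Delta)^{-1}f .
\]

\begin{theorem}\label{thm:limit}
Let $\beta\le\beta_0$, $\Lambda=\Lambda_L$, and $\rho_x=\rho$ for all $x$. Let $m=m_L$ satisfy $Lm_L\to0$. There is $\sigma^2=\sigma^2(\beta,\rho)\in[0,\delta]$ such that, for every $f$ as above, the following hold as $L\to\infty$.
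\begin{enumerate}
\item[(i)] The thermal fluctuations satisfy
\[
 \log\avg{e^{(f_L,\varphi)}}_\theta-\avg{(f_L,\varphi)}_\theta\to\tfrac12v(f)\qquad\text{in }L^2(\E).
\]
\item[(ii)] The thermal mean $\avg{(f_L,\varphi)}_\theta$ converges in law to a centred Gaussian variable of variance $\sigma^2v(f)$.
\end{enumerate}
\end{theorem}

By (i), applied to all multiples of $f$, the limiting law of the thermal fluctuations does not depend on the disorder. Under $\E\avg{\cdot}_\theta$, the thermal fluctuations and the thermal mean therefore converge to two independent free fields, and their sum has variance $(1+\sigma^2)v(f)$.

The theorems do not cover the whole predicted Gaussian phase, which is $\beta<1/(4\pi)$ in our normalisation. We also do not treat Dirichlet boundary conditions, and we do not prove that $\sigma>0$.

\subsubsection{Arbitrary phases}

Both theorems rest on the following deterministic estimate.

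\begin{theorem}\label{thm:cov}
Let $\beta\le\beta_0$. For all $\Lambda$ satisfying \eqref{e:growth}, all $(\rho_x)$, all $m^2\in(0,1]$ and all $\theta$, the covariance matrix $\Sigma_\theta$ of $\varphi$ under $\avg{\cdot}_\theta$ satisfies
\begin{equation}\label{e:cov}
 (1-\delta)G\le\Sigma_\theta\le(1+\delta)G .
\end{equation}
\end{theorem}

For the integer-valued field on square domains of $\Z^2$, a lower bound $\Sigma_\theta\ge cG$ is proved in \cite[Theorem~1.8]{GS} by extending the Fr\"ohlich--Spencer expansion. The upper bound is a Brascamp--Lieb inequality for a measure that is far from log-concave. Our proof of \eqref{e:cov} uses no expansion, correlation inequality or planarity. For example, it shows that on any graph of quadratic growth the massless integer-valued field has $\operatorname{Var}(\varphi_x-\varphi_y)$ within a factor $1\pm\delta$ of $\beta^{-1}$ times the effective resistance between $x$ and $y$.

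\section{Induction on renormalised Hamiltonians}\label{sec:induction}

From now on we multiply $\varphi$ and $\theta$ by $\sqrt\beta$. The inverse temperature is then $1$, and the measures $\rho_x$ have period
\[
 a=2\pi\sqrt\beta\le1 .
\]
We write $\rho=\prod_x\rho_x$. Unless stated otherwise, $C$ and $c$ depend only on $D$.

\subsection{Gaussian decomposition}

The scale is labelled by $s\in(0,4]$, which corresponds to distances of order $s^{-1/2}$. Set
\[
 G_s=(A+s)^{-1},\qquad A_s^t=s-s^2(tA+s)^{-1},\qquad A_s=A^1_s .
\]
Since $\partial_tA_s^t=s^2A(tA+s)^{-2}$,
\begin{equation}\label{e:dt}
 cs^2A\le\partial_tA_s^t\le s/2\qquad(\tfrac12\le t\le2).
\end{equation}
With $\kappa=s/3$ we have $1/s+1/\kappa=4/s$, and hence
\begin{equation}\label{e:gaussflow}
 \kappa-\kappa^2(A_s^t+\kappa)^{-1}=A^t_{s/4}.
\end{equation}

Locality is measured by exponential weights, as in \cite{CT}. For $b\in(0,1]$, let $\mathcal W_b$ be the set of $w:\Lambda\to\R$ with $|w_x-w_y|\le b$ for $x\sim y$. We regard $e^w$ as a diagonal matrix. For a matrix $M$, define the submultiplicative norm
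\[
 \|M\|_b=\sup_{w\in\mathcal W_b}\|e^wMe^{-w}\| .
\]
We write $M\succeq_b\lambda$ if $(f,e^wMe^{-w}f)\ge\lambda|f|^2$ for all $f$ and all $w\in\mathcal W_b$. If $\lambda>0$, this implies $\|M^{-1}\|_b\le1/\lambda$. Moreover,
\begin{equation}\label{e:interp}
 |M_{xy}|\le\|M\|_b\,e^{-b\,d(x,y)},\qquad \|M\|_{b/2}^2\le\|M\|\,\|M\|_b .
\end{equation}
The first bound is the choice $w=b\,d(\cdot,y)$. The second is the three lines theorem for $z\mapsto e^{zw}Me^{-zw}$.

Since $\cosh b-1\le b^2$, the Laplacian satisfies $A\succeq_b-Db^2$, and clearly $\|A\|_1\le4D$. Set
\[
 b_s=\frac{\sqrt s}{4\sqrt D},\qquad\text{so that }2b_s\le1\text{ and }b_{s/4}=b_s/2 .
\]
It follows that
\begin{equation}\label{e:Gbd}
 \|G_s\|_{b_s}\le\frac{16}{15s},\qquad\|G_s\|_{2b_s}\le\frac4{3s},\qquad\|A_s\|_{2b_s}\le3s .
\end{equation}
Finally, \eqref{e:growth} gives
\begin{equation}\label{e:sum}
 \sum_ye^{-b\,d(x,y)}\le Cb^{-2}\qquad(0<b\le2).
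\end{equation}

\subsection{Renormalised Hamiltonian}

The renormalised Hamiltonian at scale $s$ is the smooth function of $\psi\in\R^\Lambda$ given by
\begin{equation}\label{e:Hs}
 H_s(\psi)=-\log\int e^{-\frac12(\varphi,A\varphi)-\frac s2|\varphi-\psi|^2}\rho(d\varphi).
\end{equation}
Let $\Sigma_s(\psi)$ be the covariance of $\varphi$ under the probability measure defined by this integral. Then
\begin{equation}\label{e:HessSigma}
 \He H_s(\psi)=s-s^2\Sigma_s(\psi).
\end{equation}
By convolution of Gaussians, $H_{s/4}=RH_s$ up to an additive constant, where
\[
 RW(\psi')=-\log\int e^{-W(\psi)-\frac\kappa2|\psi-\psi'|^2}d\psi,\qquad\kappa=s/3 .
\]
We call the probability measure defined by the last integral the \emph{fluctuation measure} of $W$, and denote it by $\nu=\nu_{W,\psi'}$. Derivatives with respect to $\psi'$ are given by
\begin{equation}\label{e:deriv}
 \nabla RW=\kappa(\psi'-\E_\nu\psi),\quad\He RW=\kappa-\kappa^2\cov_\nu(\psi),\quad\nabla\E_\nu\Phi=\kappa\cov_\nu(\psi,\Phi).
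\end{equation}

We call a function $W$ \emph{periodic} if $W(\psi+a\one)=W(\psi)$. Since $A\one=0$, each $H_s$ is periodic. The \emph{neutral part} of a periodic function is
\[
 \bar W(\psi)=\frac1a\int_0^aW(\psi+t\one)\,dt,
\]
and $W-\bar W$ is its \emph{charged part}. We write $\partial_\one W=(\one,\nabla W)$. The map $R$ commutes with translations of the field. Hence it maps periodic functions to periodic functions and neutral ones to neutral ones, and
\begin{equation}\label{e:transport}
 \partial_\one RW=\E_\nu(\partial_\one W).
\end{equation}

\subsection{One step of renormalisation}

Let $H$ be smooth and periodic. We consider the following assumptions with parameters $(s,\eta,\epsilon)$. All bounds are required to hold uniformly in $\psi$.

\medskip\noindent{\bf A1. Convexity.}
\[
 A_s^{1-\eta}\le\He\bar H\le A_s^{1+\eta},\qquad\|\He(H-\bar H)\|\le\eta s^2 .
\]

\noindent{\bf A2. Locality.}
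\[
 \|\He H-A_s\|_{2b_s}\le7s .
\]

\noindent{\bf A3. Charged part.} There are smooth periodic functions $\Phi_x$, $x\in\Lambda$, with
\[
 \partial_\one H=\sum_x\Phi_x,\qquad\bar\Phi_x=0,\qquad|e^{b_sd(x,\cdot)}\nabla\Phi_x|\le\epsilon .
\]

Assumptions (A1) and (A2) make the fluctuation measure log-concave with decaying correlations. Assumption (A3) is the one that improves under $R$. It improves so quickly that we can afford to lose powers of $s$ in (A1).

\begin{theorem}\label{thm:step}
There is $C_0=C_0(D)$ such that the following holds. Assume that $H$ satisfies (A1)--(A3) with parameters $(s,\eta,\epsilon)$, and set
\[
 \eta_+=\eta+C_0s^{-6}\epsilon^{1/4},\qquad\epsilon_+=C_0\sqrt a\,\epsilon .
\]
If $\eta_+\le10^{-4}$, then $H_+=RH$ satisfies (A1)--(A3) with parameters $(s/4,\eta_+,\epsilon_+)$.
\end{theorem}

\begin{corollary}\label{cor:iterate}
Let $C_0\sqrt a\le2^{-52}$ and $s_0\in[1,4]$. Assume that $H_{s_0}$ satisfies (A1)--(A3) with parameters $(s_0,\eta_0,\epsilon_0)$, and that $\eta:=\eta_0+2C_0\epsilon_0^{1/4}\le10^{-4}$. Then, for all $s=4^{-j}s_0$ with $j\ge0$ and all $\psi$,
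\[
 (1-C\eta)G_s\le\Sigma_s(\psi)\le(1+C\eta)G_s .
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:step} repeatedly, with $s_j=4^{-j}s_0$. We have $\epsilon_j\le2^{-52j}\epsilon_0$ and $s_j^{-6}\le2^{12j}$. Thus $\eta_{j+1}-\eta_j\le C_02^{-j}\epsilon_0^{1/4}$, and $\eta_j\le\eta$ for all $j$. By (A1) and \eqref{e:HessSigma},
\[
 ((1+\eta)A+s)^{-1}-\eta\le\Sigma_s(\psi)\le((1-\eta)A+s)^{-1}+\eta .
\]
The claim follows since $G_s\ge(2D+4)^{-1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:step}}

We assume (A1)--(A3) with $\eta\le10^{-4}$, and write $b=b_s$ and $U=H-\bar H$. We treat the fluctuation measure, the charged part and the neutral part in turn.

\subsubsection{The fluctuation measure}

\begin{lemma}\label{lem:fluct}
Let $W=\bar H+tU$ with $t\in[0,1]$, and let $\nu=\nu_{W,\psi'}$. For $w\in\mathcal W_b$ and smooth $\Phi$ with bounded gradient,
\begin{align}
 \kappa\,|e^w\cov_\nu(\psi,\Phi)|&\le2\sup|e^w\nabla\Phi|,\label{e:covw}\\
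 \kappa\,|\cov_\nu(\psi,\Phi)|&\le\sqrt s\,\sup|\Phi|.\label{e:covsup}
\end{align}
Moreover $\|\He RW\|_b\le s$, and all third partial derivatives of $RW$ are bounded by $C$.
\end{lemma}

\begin{proof}
By (A1) and \eqref{e:dt}, $\|\He H-A_s\|\le\eta s/2+\eta s^2\le5\eta s$. With (A2) and \eqref{e:interp}, this gives
\[
 \|\He H-A_s\|_b\le\sqrt{35\eta}\,s\le s/10 .
\]
The same bound holds for $W$, which is an average of translates of $H$. By \eqref{e:Gbd}, $A_s+\kappa=\frac43s-s^2G_s\succeq_b\frac4{15}s$. Therefore
\begin{equation}\label{e:convex}
 \He W+\kappa\succeq_bs/6 .
\end{equation}
Now \eqref{e:covw} follows from Lemma~\ref{lem:HS}.

The case $w=0$ of \eqref{e:convex} and the Brascamp--Lieb inequality \eqref{e:BL} give $\cov_\nu(\psi)\le6/s$. By the Cauchy--Schwarz inequality, $|\cov_\nu(\psi,\Phi)|\le\sqrt{6/s}\,\sup|\Phi|$, which implies \eqref{e:covsup}.

Applying \eqref{e:covw} to linear $\Phi$ gives $\kappa\|\cov_\nu(\psi)\|_b\le2$. Thus $\|\He RW\|_b\le3\kappa=s$ by \eqref{e:deriv}. Finally, up to sign, a third derivative of $RW$ is $\kappa^3$ times a third centred moment of $\nu$. By \eqref{e:subgauss} such a moment is at most $Cs^{-3/2}$.
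\end{proof}

In particular, since $2b_{s/4}=b$, the lemma and \eqref{e:Gbd} give
\[
 \|\He H_+-A_{s/4}\|_{2b_{s/4}}\le s+3s/4=7(s/4).
\]
This is (A2) for $H_+$.

\subsubsection{The charged part}

\begin{lemma}\label{lem:charged}
$H_+$ satisfies (A3) at scale $s/4$, with $\epsilon$ replaced by $C\sqrt a\,\epsilon$.
\end{lemma}

\begin{proof}
The function $t\mapsto\Phi_x(\psi+t\one)$ has period $a$ and mean zero. By the Cauchy--Schwarz inequality and \eqref{e:sum},
\begin{equation}\label{e:gain}
 \sup|\Phi_x|\le a\sup|\partial_\one\Phi_x|\le a\,|e^{-bd(x,\cdot)}|\,\epsilon\le Cas^{-1/2}\epsilon .
\end{equation}
Let $\Psi_x(\psi')=\E_\nu\Phi_x$ with $\nu=\nu_{H,\psi'}$. This is a smooth periodic function. By \eqref{e:deriv}, we can estimate its gradient in two ways, using either \eqref{e:covsup} and \eqref{e:gain}, or \eqref{e:covw}:
\[
 |\nabla\Psi_x|\le Ca\epsilon,\qquad|e^{bd(x,\cdot)}\nabla\Psi_x|\le2\epsilon .
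\]
Since $b_{s/4}=b/2$, the Cauchy--Schwarz inequality gives
\[
 |e^{b_{s/4}d(x,\cdot)}\nabla\Psi_x|^2\le|\nabla\Psi_x|\,|e^{bd(x,\cdot)}\nabla\Psi_x|\le Ca\epsilon^2 .
\]
By \eqref{e:transport}, $\partial_\one H_+=\sum_x\Psi_x$. The neutral part of $\partial_\one H_+$ vanishes because $H_+$ is periodic. Thus $\partial_\one H_+=\sum_x(\Psi_x-\bar\Psi_x)$, and the functions $\Psi_x-\bar\Psi_x$ have the required properties.
\end{proof}

This is where two dimensions are essential. The factor $s^{-1/2}$ in \eqref{e:gain} comes from the volume growth, and it cancels the factor $\sqrt s$ in \eqref{e:covsup}.

\subsubsection{The neutral part}

We compare $H_+$ with the neutral function $R\bar H$. Let $F=RH-R\bar H$.

\begin{lemma}\label{lem:F}
For all $x,y\in\Lambda$, we have $|\partial_x\partial_yF|\le C\epsilon^{1/4}s^{-1/2}e^{-bd(x,y)/2}$.
\end{lemma}

\begin{proof}
By (A3) and \eqref{e:sum}, $|\partial_y\partial_\one H|\le\sum_x\epsilon e^{-bd(x,y)}\le C\epsilon/s$. Since $\partial_yU$ is the charged part of $\partial_yH$, it follows that $|\partial_yU|\le C\epsilon/s$ for all $y$.

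Let $\nu_t$ be the fluctuation measure of $\bar H+tU$. By \eqref{e:deriv},
\[
 \nabla F=\kappa\int_0^1\cov_{\nu_t}(\psi,U)\,dt .
\]
We apply \eqref{e:covw} with $w=-b\,d(y,\cdot)$, and then \eqref{e:sum}, to get $|\partial_yF|\le C\epsilon s^{-3/2}$.

By Lemma~\ref{lem:fluct}, $|\partial_x^2\partial_yF|\le C$. The inequality $\|g'\|_\infty^2\le4\|g\|_\infty\|g''\|_\infty$ for functions on $\R$, applied to $\partial_yF$ as a function of the $x$-th coordinate, gives
\[
 |\partial_x\partial_yF|\le C\epsilon^{1/2}s^{-3/4}.
\]
On the other hand, $|\partial_x\partial_yF|\le2se^{-bd(x,y)}$ by Lemma~\ref{lem:fluct} and \eqref{e:interp}. The claim follows from the geometric mean of these two bounds and $s\le4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
It remains to verify (A1). Since $R\bar H$ is neutral,
\[
 \bar H_+=R\bar H+\bar F,\qquad H_+-\bar H_+=F-\bar F .
\]
The fluctuation measure of $\bar H$ has Hessian between $A_s^{1-\eta}+\kappa$ and $A_s^{1+\eta}+\kappa$. By \eqref{e:BL}, \eqref{e:deriv} and \eqref{e:gaussflow},
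\begin{equation}\label{e:noloss}
 A_{s/4}^{1-\eta}\le\He R\bar H\le A_{s/4}^{1+\eta},
\end{equation}
with no loss in $\eta$.

The matrix $\He\bar F$ is symmetric, annihilates constants, and obeys the bound of Lemma~\ref{lem:F}. By Lemma~\ref{lem:kernel},
\[
 \pm\He\bar F\le C\epsilon^{1/4}s^{-7/2}A .
\]
By the lower bound in \eqref{e:dt}, adding this to \eqref{e:noloss} increases $\eta$ by at most $C\epsilon^{1/4}s^{-11/2}$. Finally, Lemma~\ref{lem:F} and \eqref{e:sum} give
\[
 \|\He(F-\bar F)\|\le C\epsilon^{1/4}s^{-3/2}\le C\epsilon^{1/4}s^{-6}(s/4)^2 .
\]
Thus (A1) holds with $\eta_+$ if $C_0$ is large enough.
\end{proof}

\section{Arbitrary phases}\label{sec:arbitrary}

Define the free energy as a function of the phases by
\begin{equation}\label{e:V}
 V_s(\theta)=-\log\int e^{-\frac12(\varphi-\theta,\,G_s^{-1}(\varphi-\theta))}\rho(d\varphi).
\end{equation}
Completing the square in \eqref{e:Hs} gives
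\begin{equation}\label{e:HV}
 H_s(\psi)=\tfrac12(\psi,A_s\psi)+V_s(sG_s\psi).
\end{equation}

\subsection{The first scale}

As in \cite{FS,BB,BPR}, we first smooth the measures $\rho_x$ by integrating out a part of the field that is independent from site to site.

\begin{proposition}\label{prop:first}
Let $s\in[1,4]$, and let $a$ be small enough depending on $D$. Then $H_s$ satisfies (A1)--(A3) with $\eta,\epsilon\le Ce^{-c/a^2}$.
\end{proposition}

\begin{proof}
Let $b=2b_s$, $M=4D+4$ and $\gamma=1/(16M^2)$. Then $\|A+s\|_1\le M$. The matrix $\tilde G=G_s-\gamma$ is positive definite, and
\[
 \tilde G^{-1}=\sum_{n\ge0}\gamma^n(A+s)^{n+1},\qquad\|\tilde G^{-1}-(A+s)\|_1\le\tfrac18 .
\]
Let $e^{-v_x}$ be the convolution of $\rho_x$ with the Gaussian density of variance $\gamma$. Its $n$-th Fourier coefficient is at most $e^{-2\pi^2\gamma n^2/a^2}$ times the zeroth one in absolute value. Hence $\|v_x''\|_\infty\le\omega:=Ce^{-c/a^2}$. Up to an additive constant,
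\[
 V_s(\theta)=-\log\int e^{-\frac12(\xi-\theta,\tilde G^{-1}(\xi-\theta))-\sum_xv_x(\xi_x)}d\xi .
\]
Since $A+s\succeq_b3s/4$, the Hessian of the energy in this integral satisfies $\tilde G^{-1}+\operatorname{diag}(v_x'')\succeq_b\frac12$ when $\omega\le\frac18$.

Translating $\xi$ by $\theta$ shows that $\partial_yV_s$ is the expectation of $v_y'(\xi_y)$. Differentiating again,
\[
 (\He V_s)f=\tilde G^{-1}\cov\Big(\xi,\sum_yf_yv_y'(\xi_y)\Big).
\]
By Lemma~\ref{lem:HS}, $\|\He V_s\|_b\le C\omega$. By \eqref{e:HV} and \eqref{e:Gbd}, therefore,
\begin{equation}\label{e:first}
 \|\He H_s-A_s\|_b\le C\omega .
\end{equation}

This gives (A2). The same bound holds for $\bar H_s$, so $U=H_s-\bar H_s$ satisfies $\|\He U\|_b\le C\omega$. The matrix $\He\bar H_s-A_s$ annihilates constants. By \eqref{e:interp} and Lemma~\ref{lem:kernel} it lies between $-C\omega A$ and $C\omega A$, and (A1) follows from \eqref{e:dt}. For (A3), take $\Phi_x=\partial_xU$. Then $\sum_x\Phi_x=\partial_\one H_s$ and $\bar\Phi_x=0$, and $|e^{b_sd(x,\cdot)}\nabla\Phi_x|\le\|\He U\|_b$.
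\end{proof}

\subsection{Proof of Theorem~\ref{thm:cov}}

Choose $j\ge0$ such that $s_0=4^jm^2\in[1,4)$. For small $\beta$, Proposition~\ref{prop:first} shows that Corollary~\ref{cor:iterate} applies with $\eta\le Ce^{-c/\beta}$. For $s=m^2$, completing the square as in \eqref{e:HV} shows that $\Sigma_\theta=\Sigma_s(\psi)$ with $\psi=s^{-1}G_s^{-1}\theta$. The corollary then gives \eqref{e:cov}.\qed

\section{Random phases}\label{sec:random}

The phases are now independent and uniform on $[0,a)$. We write $k=2\pi/a\ge1$, and let $\delta$ be the constant of Theorem~\ref{thm:cov}. The bounds below involve $C\delta^2$, which is at most $\delta$ after decreasing $\beta_0$.

\subsection{Proof of Theorem~\ref{thm:var}}

Let $V=V_{m^2}$ and $G=G_{m^2}$. Differentiating \eqref{e:V}, and completing the square, gives
\begin{gather}
 \nabla V=-G^{-1}\avg{\varphi}_\theta,\qquad\He V=G^{-1}-G^{-1}\Sigma_\theta G^{-1},\label{e:Vderiv}\\
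 \log\avg{e^{(f,\varphi)}}_\theta=\tfrac12(f,Gf)+V(\theta)-V(\theta+Gf).\label{e:tilt}
\end{gather}
The function $V$ is smooth and has period $a$ in each coordinate. Thus $\E V(\theta+u)$ does not depend on $u$, and all derivatives of $V$ have mean zero. This is the statistical tilt symmetry \cite{SVBO,HF}. We write
\[
 V(\theta)=\sum_{q\in\Z^\Lambda}\hat V(q)e^{ik(q,\theta)},
\]
and call $q$ a \emph{charge}. The next lemma turns a bound on thermal covariances into a bound on disorder variances. Poincar\'e inequalities in the disorder variables were used in this way in \cite{NS}.

\begin{lemma}\label{lem:fourier}
For all $m^2\in(0,1]$ and $u\in\R^\Lambda$,
\begin{align}
 |(\He V)u|^2&\le C\delta^2(u,G^{-1}u),\label{e:lip}\\
 \sum_q|\hat V(q)|^2(q,Gq)(q,u)^2&\le\delta^2k^{-4}(u,G^{-1}u),\label{e:energy}\\
 \E(u,\nabla V)^2=k^2\sum_q|\hat V(q)|^2(q,u)^2&\le C\delta^2(u,G^{-1}u).\label{e:meanvar}
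\end{align}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:cov} and \eqref{e:Vderiv}, $\|G^{1/2}(\He V)G^{1/2}\|\le\delta$. Hence
\[
 |G^{1/2}(\He V)u|^2\le\delta^2(u,G^{-1}u).
\]
This implies \eqref{e:lip}, because $G\ge c$. Taking the expectation and using Parseval's identity gives \eqref{e:energy}. Finally, $(q,Gq)\ge c$ for every nonzero charge, so \eqref{e:energy} implies \eqref{e:meanvar}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
By Jensen's inequality and \eqref{e:tilt},
\[
 \log\E\avg{e^{(f,\varphi)}}_\theta\ge\E\log\avg{e^{(f,\varphi)}}_\theta=\tfrac12(f,Gf).
\]
For the upper bound, let $u=Gf$ and $X=\avg{(f,\varphi)}_\theta=-(u,\nabla V)$. Since $\He V\ge-\delta G^{-1}$, \eqref{e:tilt} gives
\[
 \log\avg{e^{(f,\varphi)}}_\theta\le X+\tfrac{1+\delta}2(f,Gf).
\]
The variable $X$ has mean zero, and $|\nabla X|^2\le C\delta^2(f,Gf)$ by \eqref{e:lip}. The uniform measure on a product of circles of length $a\le1$ satisfies a logarithmic Sobolev inequality with a universal constant. Herbst's argument \cite[Chapter~5]{Ledoux} thus gives $\E e^X\le e^{C\delta^2(f,Gf)}$. This proves \eqref{e:laplace} after replacing $\delta$ by $2\delta$. The variance bounds follow by expanding \eqref{e:laplace} to second order at $f=0$.
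\end{proof}

\subsection{Infinite volume limit}

For the rest of the section we are in the setting of Theorem~\ref{thm:limit}, with $L$ so large that $m_L\le1/L$. Constants may now depend on $\beta$ and on the test function. We identify $\Lambda_L$ with a square in $\Z^2$ centred at the origin, and realise the phases for all $L$ by one family $(\theta_x)_{x\in\Z^2}$. Let
\[
 Y_{L,s}=\partial_0V_s\ \text{ on }\Lambda_L,\qquad Y_L=Y_{L,m_L^2},
\]
where $\partial_0$ is the derivative with respect to the phase at the origin. We write $\|\cdot\|_{L^2}$ for the norm of $L^2(\E)$.

\begin{proposition}\label{prop:Y}
As $L\to\infty$, $Y_L$ converges in $L^2(\E)$ to a limit $Y$ that depends only on $\beta$ and $\rho$.
\end{proposition}

The proposition is an immediate consequence of the next two lemmas.

\begin{lemma}\label{lem:mass}
For $L^{-2}\le s\le1$, we have $\|Y_L-Y_{L,s}\|_{L^2}\le Cs^{1/4}$.
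\end{lemma}

\begin{proof}
Let $0<s'<s\le1$ and $\Gamma=G_{s'}-G_s=(s-s')G_sG_{s'}$. Up to an additive constant,
\[
 V_{s'}(\theta)=-\log\int e^{-\frac12(\xi,\Gamma^{-1}\xi)-V_s(\theta+\xi)}d\xi .
\]
Let $\nu$ be the corresponding law of $\xi$. Then
\[
 \nabla V_{s'}(\theta)=\E_\nu\nabla V_s(\theta+\xi)=-\Gamma^{-1}\E_\nu\xi,\qquad\He V_{s'}=\Gamma^{-1}-\Gamma^{-1}\cov_\nu(\xi)\Gamma^{-1}.
\]
Since $\He V_{s'}$ has mean zero, $\E\cov_\nu(\xi)=\Gamma$. Together with \eqref{e:meanvar} and $\Gamma G_{s'}^{-1}\le1$, this gives
\begin{equation}\label{e:xi}
 \E\,\E_\nu(\xi\xi^T)\le\Gamma+\Gamma G_{s'}^{-1}\Gamma\le2\Gamma .
\end{equation}
Let $\xi^\perp$ be the projection of $\xi$ orthogonal to the constants. By periodicity, the constant part of $\xi$ can be reduced modulo $a$ in $\nabla V_s(\theta+\xi)$. Hence, by \eqref{e:lip},
\[
 |\nabla V_s(\theta+\xi)-\nabla V_s(\theta)|^2\le C(\xi^\perp,G_s^{-1}\xi^\perp)+CsL^2 .
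\]
By \eqref{e:xi}, the expectation of $(\xi^\perp,G_s^{-1}\xi^\perp)$ is at most $2s\tr^\perp G_{s'}$, where the trace omits the constant mode. By Fourier analysis, $\tr^\perp G_{s'}\le CL^2\log(2+\min(L,1/\sqrt{s'}))$. Jensen's inequality and translation invariance now give
\[
 \|Y_{L,s'}-Y_{L,s}\|_{L^2}^2\le Cs\log\big(2+\min(L,1/\sqrt{s'})\big).
\]
The right-hand side is at most $C\sqrt s$ if $s'=s/4$ or if $s\le4L^{-2}$. Starting from $s$, divide by $4$ until the interval $[L^{-2},4L^{-2})$ is reached, and then pass to $m_L^2$ in one step. Summing the errors proves the claim.
\end{proof}

\begin{lemma}\label{lem:volume}
For fixed $s\in(0,1]$, $Y_{L,s}$ converges in $L^2(\E)$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Here $\avg{\cdot}_\theta$ has squared mass $s$, and constants depend on $s$. By \eqref{e:Vderiv}, it suffices to show that $\avg{\varphi_x}_\theta$ converges for fixed $x$. We take $x=0$, the general case being the same. By Theorem~\ref{thm:var}, $\E\avg{\varphi_y^4}_\theta\le C$ uniformly in $y$ and $L$. It is thus enough to prove convergence in probability.

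Let $B=[-r,r]^2$ with $L>2r+4$, and let $\partial B$ be its outer boundary. Let $M^\tau(\theta)$ be the thermal mean of $\varphi_0$ in $B$ with boundary values $\tau\in\R^{\partial B}$. It does not depend on $L$, and it is increasing in $\tau$ by the FKG inequality \cite{Preston}.

As in \eqref{e:Vderiv}, $M^\tau$ differs from the mean of the massive free field with boundary values $\tau$ by a derivative of a periodic function of $\theta$. The two therefore have the same expectation. Let $M^+$, $M^0$ and $M^-$ correspond to the constant boundary values $r$, $0$ and $-r$. The random walk representation of the massive free field gives
\[
 \E(M^+-M^-)\le Cre^{-cr}.
\]
Let $\mathcal A=\{\max_{\partial B}|\varphi|\le r\}$. By the Markov property and monotonicity,
\[
 \big|\avg{\varphi_01_{\mathcal A}}_\theta-M^0\avg{1_{\mathcal A}}_\theta\big|\le M^+-M^- .
\]
By Chebyshev's inequality $\E\avg{1_{\mathcal A^c}}_\theta\le C/r$, and so $\E\avg{|\varphi_0|1_{\mathcal A^c}}_\theta\le C/\sqrt r$. Since $\avg{\varphi_0}_\theta$ is tight, we conclude that $\avg{\varphi_0}_\theta-M^0\to0$ in probability as $r\to\infty$, uniformly in $L>2r+4$. Hence $\avg{\varphi_0}_\theta$ is a Cauchy sequence in probability.
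\end{proof}

Let $\hat V_L$ denote the Fourier coefficients of $V_{m_L^2}$ on $\Lambda_L$. They are invariant under translations and lattice rotations of $q$. The Fourier coefficients of $Y_L$ are $ikq_0\hat V_L(q)$. By Proposition~\ref{prop:Y}, the limit
\begin{equation}\label{e:coeff}
 \hat V_\infty(q)=\lim_{L\to\infty}\hat V_L(q)
\end{equation}
therefore exists for every nonzero charge $q$ of finite support in $\Z^2$.

We also need that charges of large support contribute little. Let $\diam q$ be the diameter of the support of $q$, and let $\mathcal F_n$ be generated by the phases within distance $n/2$ of the origin. Since $\sum_xq_x^2\ge1$ for $q\ne0$,
\[
 \frac1{L^2}\sum_{\diam q>n}|\hat V_L(q)|^2\le\sum_{\diam q>n}q_0^2|\hat V_L(q)|^2\le\|Y_L-\E(Y_L|\mathcal F_n)\|_{L^2}^2 .
\]
Using Proposition~\ref{prop:Y} again, we obtain
\begin{equation}\label{e:tight}
 \lim_{n\to\infty}\limsup_{L\to\infty}\frac1{L^2}\sum_{\diam q>n}|\hat V_L(q)|^2=0 .
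\end{equation}

\subsection{Proof of Theorem~\ref{thm:limit}}

Let $u=Gf_L$ and $h=(-\Delta)^{-1}f$. By Fourier series, $u_x=h_L(x/L)$ with $h_L\to h$ in $C^2(\mathbb T^2)$. In particular the discrete gradient of $u$ is $O(1/L)$, and
\[
 (u,G^{-1}u)=(f_L,Gf_L)\to\int_{\mathbb T^2}|\nabla h|^2 ,
\]
which is $v(f)$ in the present units.

For $K>0$, we split the charges according to whether $(q,Gq)\le K$. By \eqref{e:energy},
\begin{equation}\label{e:high}
 \sum_{(q,Gq)>K}|\hat V_L(q)|^2(q,u)^2\le C/K .
\end{equation}
By Lemma~\ref{lem:charge}, for large $L$, every charge with $(q,Gq)\le K$ satisfies
\begin{equation}\label{e:low}
 (q,\one)=0,\qquad|q|\le C_K,\qquad|(q,u)|\le C_K/L .
\end{equation}

\medskip\noindent\emph{Thermal fluctuations.}
By \eqref{e:Vderiv} and \eqref{e:tilt}, we must show that $V(\theta+u)-V(\theta)-(u,\nabla V(\theta))$ tends to $0$ in $L^2(\E)$. Its second moment is
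\[
 \sum_q|\hat V_L(q)|^2\,|e^{ik(q,u)}-1-ik(q,u)|^2\le C\sum_q|\hat V_L(q)|^2(q,u)^2\min\{1,(q,u)^2\}.
\]
By \eqref{e:meanvar}, \eqref{e:high} and \eqref{e:low}, this is at most $C/K+C_K/L^2$. Letting $L\to\infty$ and then $K\to\infty$ proves (i).

\medskip\noindent\emph{Thermal mean.}
We have
\[
 X:=\avg{(f_L,\varphi)}_\theta=-ik\sum_q(q,u)\hat V_L(q)e^{ik(q,\theta)} .
\]
Let $Q_n$ be the set of nonzero charges with $(q,\one)=0$, $|q|\le n$ and $\diam q\le n$. Let $X_n$ be the part of the sum over $Q_n$. For $n\ge C_K$ and large $L$, \eqref{e:high} and \eqref{e:low} give
\[
 \E(X-X_n)^2\le\frac CK+\frac{C_K}{L^2}\sum_{\diam q>n}|\hat V_L(q)|^2 .
\]
By \eqref{e:tight}, it follows that
\begin{equation}\label{e:approx}
 \lim_{n\to\infty}\limsup_{L\to\infty}\E(X-X_n)^2=0 .
\end{equation}

Now fix $n$. For large $L$, the set $Q_n$ consists of the translates of a finite set $\tilde Q_n$ of charges on $\Z^2$. If $q^x$ is the translate of $q\in\tilde Q_n$ by $x$, and $p(q)=\sum_yq_yy$ is its dipole moment, then uniformly in $x$,
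\[
 (q^x,u)=L^{-1}p(q)\cdot\nabla h(x/L)+o(L^{-1}).
\]
Thus $X_n$ is a sum of $L^2$ centred real variables of size $O(1/L)$, with a fixed range of dependence. By \eqref{e:coeff}, its variance converges to
\[
 k^2\sum_{q\in\tilde Q_n}|\hat V_\infty(q)|^2\int_{\mathbb T^2}(p(q)\cdot\nabla h)^2=\sigma_n^2\int_{\mathbb T^2}|\nabla h|^2,
\]
where
\[
 \sigma_n^2=\frac{k^2}2\sum_{q\in\tilde Q_n}|\hat V_\infty(q)|^2|p(q)|^2 ,
\]
and where we used the invariance under rotation by $\pi/2$. By the central limit theorem for finitely dependent variables \cite{CS}, $X_n$ converges in law to a centred Gaussian variable with this variance (which may be zero).

The sequence $\sigma_n^2$ is increasing, and it is bounded by $\delta$ by \eqref{e:meanvar}. Let $\sigma^2$ be its limit. Then (ii) follows from \eqref{e:approx}.\qed

\appendix

\section{Covariance estimates for convex energies}

Let $W:\R^\Lambda\to\R$ be smooth, with bounded Hessian and $\He W\ge\lambda>0$, and let $\nu\propto e^{-W(\psi)}d\psi$. If $B_-\le\He W\le B_+$ for constant positive definite matrices $B_\pm$, then
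\begin{equation}\label{e:BL}
 B_+^{-1}\le\cov_\nu(\psi)\le B_-^{-1}.
\end{equation}
The upper bound is the Brascamp--Lieb inequality \cite{BL}. The lower bound is the Cram\'er--Rao inequality, which follows from $\cov_\nu(\psi,\nabla W)=\mathrm{id}$ and $\cov_\nu(\nabla W)=\E_\nu\He W$. Applying the upper bound to linear tilts of $\nu$ gives
\begin{equation}\label{e:subgauss}
 \log\E_\nu e^{(f,\psi-\E_\nu\psi)}\le|f|^2/(2\lambda).
\end{equation}

Let $\mathcal L=-\sum_x\partial_x^2+(\nabla W,\nabla)$, a nonnegative operator on $L^2(\nu)$, and let it act componentwise on vector fields. For smooth $\Phi$ with bounded gradient, the Helffer--Sj\"ostrand representation \cite{HS} states that
\[
 \cov_\nu(\psi,\Phi)=\E_\nu g,\qquad\text{where }(\mathcal L+\He W)g=\nabla\Phi .
\]

\begin{lemma}\label{lem:HS}
If $\He W\succeq_b\lambda>0$ everywhere, then for all $w\in\mathcal W_b$,
\[
 |e^w\cov_\nu(\psi,\Phi)|\le\lambda^{-1}\sup|e^w\nabla\Phi| .
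\]
\end{lemma}

\begin{proof}
The operator $\mathcal L$ commutes with $e^w$, so $\tilde g=e^wg$ solves
\[
 (\mathcal L+e^w(\He W)e^{-w})\tilde g=e^w\nabla\Phi .
\]
Pairing with $\tilde g$ gives $\lambda\,\E_\nu|\tilde g|^2\le\E_\nu(\tilde g,e^w\nabla\Phi)$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Two elementary estimates}

\begin{lemma}\label{lem:kernel}
Assume \eqref{e:growth}. Let $M$ be symmetric with $M\one=0$ and $|M_{xy}|\le e^{-b\,d(x,y)}$, where $0<b\le1$. Then $\pm M\le Cb^{-6}A$.
\end{lemma}

\begin{proof}
We have $(f,Mf)=-\frac12\sum_{x,y}M_{xy}(f_x-f_y)^2$. Choose a shortest path for each pair $(x,y)$. Then $(f_x-f_y)^2$ is at most $d(x,y)$ times the sum of the squared increments of $f$ along this path. By \eqref{e:growth}, a given edge lies on the paths of at most $D^2r^4$ pairs at distance $r$. Hence
\[
 |(f,Mf)|\le D^2\sum_{r\ge1}r^5e^{-br}\,(f,Af)\le Cb^{-6}(f,Af).\qedhere
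\]
\end{proof}

\begin{lemma}\label{lem:charge}
For every $K$ there are $C_K$ and $L_K$ such that the following holds for $L\ge L_K$ and $m\le1/L$. If $q\in\Z^{\Lambda_L}$ satisfies $(q,(A+m^2)^{-1}q)\le K$, then $(q,\one)=0$, $|q|\le C_K$, and
\[
 |(q,u)|\le C_K\max_{x\sim y}|u_x-u_y|\qquad(u\in\R^{\Lambda_L}).
\]
\end{lemma}

\begin{proof}
Since $\|A+m^2\|\le9$, we have $|q|^2\le9K$. The support of $q$ thus has at most $n=\lceil9K\rceil$ points. Let $N$ be a large number depending on $K$, and let $r_i=(4nN)^i$.

For each $i$, partition the support into clusters by linking points at distance at most $r_i$. The number of clusters can decrease at most $n-1$ times, so the partitions for $r_i$ and $r_{i+1}$ coincide for some $i<n$. With $r=nr_i$, each cluster then has diameter at most $r$, and distinct clusters are at distance more than $4Nr$.

Fix a cluster and a point in it. Let $g$ equal $1$ within distance $r$ of this point, vanish beyond distance $Nr$, and interpolate logarithmically in between. For $L$ large depending on $K$,
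\[
 (g,(A+m^2)g)\le\frac C{\log N}+C\frac{(Nr)^2}{L^2}\le\frac{2C}{\log N}.
\]
The total charge of the cluster is the integer $(q,g)$. By the Cauchy--Schwarz inequality, $(q,g)^2\le2CK/\log N$, which is less than $1$ if $N$ is large enough. Every cluster therefore has total charge zero. Since the clusters have diameters bounded in terms of $K$, the claims follow.
\end{proof}

\end{document}
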